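# Complete special Lagrangians with arbitrarily prescribed conical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take any finite family of regular special Lagrangian cones of the same phase in $\mathbb C^m$, $m\ge3$, with distinct vertices and otherwise in arbitrary position. We construct a connected, properly immersed special Lagrangian without boundary that has exactly these conical singularities. In $\mathbb C^3$ it is embedded, and in higher dimensions its only self-intersections are transverse double points. The same holds for locally finite infinite families. This removes both the tangency hypothesis and the boundary from a theorem of Dimler and Gaia. Unlike Pacini's complete examples, it needs no stability assumption.

## 1. Introduction

Throughout, $m\geq 3$, $\omega(a,b)=\langle Ja,b\rangle$ and $\Omega=dz_1\wedge\dots\wedge dz_m$. An immersion of an $m$-manifold in $\mathbb C^m$ is *special Lagrangian* (SL) if $\omega$ and $\operatorname{Im}\Omega$ pull back to zero. It is then calibrated by $\operatorname{Re}\Omega$ [HL]. Any other phase reduces to this one by a unitary rotation.

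A *cone* will mean an SL submanifold $C=\{r\sigma:r>0,\ \sigma\in\Sigma\}$ whose link $\Sigma\subset S^{2m-1}$ is compact and embedded, possibly disconnected. We write $T=O_*(r^\beta)$ if $|\nabla^kT|=O(r^{\beta-k})$ for all $k\ge0$. An immersion $\iota$ has a *conical singularity at $p$ with cone $C$* if the preimage of a small ball about $p$ lies in an end $(0,r_1)\times\Sigma$ on which
$$\iota(r,\sigma)=p+r\sigma+O_*(r^{\nu-1})\quad\text{for some }\nu>2 .$$
This is the usual notion. See [J1, §4] for its equivalence with the description by Lagrangian graphs used in [DG].

### Previous results

Two general constructions of SL submanifolds of $\mathbb C^m$ with several conical singularities are known.

* Pacini [P1, Theorem 6.10, Example 6.12] constructs examples without boundary by gluing cones and planes with Lawlor necks. The cones must be *stable* in Joyce's sense, so that the obstructions can be absorbed by moving them. This is very restrictive: the Harvey–Lawson cone is the only stable $T^2$-cone in $\mathbb C^3$ [Ha].
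* Dimler and Gaia [DG, Theorem 1], following [CHS] and [Sm], allow finitely many cones of any type. However, consecutive cones must be tangent along rays to a common affine Lagrangian plane, and the resulting submanifold has boundary. They ask for complete examples.

### New results

**Theorem A.** *Let $(p_i)_{i\in I}$ be a finite or countable family of distinct points of $\mathbb C^m$, and let $C_i$ be arbitrary cones. If $I$ is infinite, assume that each compact set meets only finitely many of the sets $p_i+\overline{C_i}$. Then there are a connected manifold $M$ without boundary and a proper SL immersion $\iota:M\to\mathbb C^m\setminus\{p_i:i\in I\}$ with the following properties.*

1. *For every $i$, $\iota$ has a conical singularity at $p_i$ with cone $C_i$.*
2. *If $m=3$, then $\iota$ is an embedding. If $m\ge4$, its only self-intersections are transverse double points, finitely many in each ball.*
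3. *If $I$ is finite, then $M$ has finite topology, $\iota$ is asymptotically conical at infinity, and the number of double points is finite.*

The cones are neither moved nor rotated. A connected SL has constant phase, so for finite families equality of phases is the only constraint.

**Corollary B.** *For every $m\geq3$, all distinct $p_1,\dots,p_N\in\mathbb C^m$ and all cones $C_1,\dots,C_N$, there is a compact embedded SL with boundary whose regular part is connected, which is smooth away from the $p_i$, and which has a conical singularity with cone $C_i$ at each $p_i$.*

This is [DG, Theorem 1] without the tangency hypothesis.

**Corollary C.** *Every closed discrete subset of $\mathbb C^3$ is the singular set of a multiplicity-one SL (hence area-minimizing) locally integral current without boundary whose regular part is connected.*

For $m\geq4$ we do not know whether the double points in Theorem A can be removed. Our examples are not graphs, so we do not improve the application in [DG] to viscosity solutions.

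### Method

Keeping a cone fixed under perturbation imposes finitely many linear conditions, indexed by harmonic functions. A plane attached by a small Lawlor neck acts as a point source of either sign. Enough such planes cancel all the obstructions, for any cone. The glued object also allows its singular cones to move while its asymptotic cone stays fixed. This gives general position without changing the prescribed data.

Gluing by Lawlor necks goes back to [Bu, Le, J2], and attaching planes in this way to [P1]. The idea of cancelling a cokernel by sufficiently many balanced gluing points is borrowed from Arezzo and Pacard's work on Kähler metrics [AP]. The gluing theorem we need is proved in Section 3.

## 2. Preliminaries

Let $G=SU(m)\ltimes\mathbb C^m$. This group preserves the SL condition.

### 2.1 Conifolds

For each cone $C$, fix $\nu(C)\in(2,3)$ that is not the degree of a nonzero homogeneous harmonic function on $C$. We let it depend only on the isometry class of the link.

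In this paper a *conifold* $X=(M,\iota)$ is an SL immersion, together with a finite set $S\subset\mathbb C^m$ of *vertices* and cones $C_p$ ($p\in S$) and $C_\infty$, satisfying two conditions.

**(C1)** Outside a compact set, $M$ is the disjoint union of ends $E_p=(0,r_1)\times\Sigma_p$ and $E_\infty=(r_2,\infty)\times\Sigma_\infty$. With $\nu_p=\nu(C_p)$,
$$\iota=p+r\sigma+O_*(r^{\nu_p-1})\ \text{ on }E_p,\qquad \iota=r\sigma+O_*(1)\ \text{ on }E_\infty .$$
Every component of $M$ meets $E_\infty$.

**(C2)** The image of $\iota$ misses $S$, and all self-intersections are transverse double points.

We allow $M$ to be disconnected or empty. Choose positive continuous functions $\rho,w$ on $M$ with $\rho=r$ on the ends, $w=r^{\nu_p-2}$ on $E_p$, and $w=r^{-5/2}$ on $E_\infty$. Both $w$ and $\rho w$ are bounded. For $K\subset M$ put
$$\|V\|_{K,k}=\sup_K\sum_{j\le k}\rho^{j-1}w^{-1}|\nabla^jV| .$$

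**Lemma 2.1.** *Let $X$ be a conifold, and suppose $\rho^{-1}|\iota_n-\iota|+|\nabla(\iota_n-\iota)|\to0$ uniformly. Then for large $n$, $\iota_n$ is an immersion satisfying (C2). Its double points and their tangent planes approach those of $\iota$. If the convergence holds on $\{|\iota|\le R\}$, the conclusion holds on $\{|\iota|\le R-1\}$.*

*Proof.* For large $n$, $\iota_n$ is an immersion, and it misses $S$ because $|\iota-p|\gtrsim\rho$ for $p\in S$. Suppose $x_n\ne y_n$ and $\iota_n(x_n)=\iota_n(y_n)\to z\in\mathbb C^m\cup\{\infty\}$.

If $z\in S\cup\{\infty\}$, both points lie in the corresponding end, at comparable radii. Dilate by $1/r(x_n)$ about $z$, or about $0$ if $z=\infty$. The maps then converge in $C^1$ on compact annuli to the inclusion of an embedded cone. This is a contradiction.

Otherwise $x_n$ and $y_n$ subconverge in $M$. The limits are distinct because $\iota$ is an immersion, so $z$ is a double point of $\iota$. Transversality is an open condition. Three preimages would have three distinct limits, which is impossible. ∎

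The same argument shows that a conifold has finitely many double points.

### 2.2 The Laplacian

Fix $\alpha\in(0,1)$. Given a radius function such as $\rho$, let $[T]_k(x)$ be the scale-invariant $C^{k,\alpha}$ norm of $T$ on a ball about $x$ whose radius is a small fixed multiple of $\rho(x)$. Thus the $j$-th derivative carries a factor $\rho^j$. We use the following standard result ([LM], and [Ma] for Hölder spaces; see also [J1, §2] and [P2]).

**Fredholm theorem.** *Consider a Riemannian manifold that is compact apart from finitely many ends. On each end suppose that the metric is a cone metric plus $O_*(r^{\delta})$ as $r\to0$, or plus $O_*(r^{-\delta})$ as $r\to\infty$, with $\delta>0$. On each end choose a weight $\beta$ that is not the degree of a nonzero homogeneous harmonic function on the model cone. Then*
$$\Delta:\{u:[u]_2\lesssim\rho^\beta\}\to\{f:[f]_0\lesssim\rho^{\beta-2}\}$$
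*is Fredholm. The harmonic functions $\psi=O(\rho^{2-m-\beta})$ form a finite-dimensional space. The functionals $f\mapsto\int f\psi$ are bounded, and their common kernel is the image of $\Delta$.*

Every $\beta\in(2-m,0)$ is admissible. Taking the weights $\nu_p$ and $-1/2$ on a conifold gives the finite-dimensional *obstruction space*
$$\mathcal O(X)=\{\psi:\ \Delta\psi=0\text{ on }M,\ \ \psi=O(r^{2-m-\nu_p})\text{ on }E_p,\ \ \psi=O(r^{5/2-m})\text{ on }E_\infty\}.$$
Its elements tend to zero at infinity. They therefore vanish on any component that is an entire plane.

### 2.3 Lagrangian normal graphs

Let $\iota$ be a Lagrangian immersion with angle $\theta$ (mod $\pi$) and cubic form $A(a,b,c)=\langle \mathrm{II}(a,b),Jc\rangle$. Identify tangent vectors with $1$-forms. For a tangent field $\xi$ and the primitive $\Lambda_z=\frac12\omega(z,\cdot)$ of $\omega$, expansion gives
$$(\iota+J\xi)^*\Lambda=\iota^*\Lambda-\eta+\tfrac12d\big(\omega(\iota,J\xi)\big),\qquad \eta:=\xi-\tfrac12A(\xi,\xi,\cdot).$$
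So $\iota+J\xi$ is Lagrangian exactly when $\eta$ is closed.

When $|A||\eta|$ is small, we solve pointwise for the small solution $\xi=\xi(\eta)$ and put $\iota^\eta=\iota+J\xi$. In an orthonormal tangent frame, $d\iota^\eta$ has complex matrix $I-A(\xi,\cdot,\cdot)+i\nabla\xi$. Hence the angle of $\iota^\eta$ is
$$\theta+\operatorname{Im}\log\det\big(I-A(\xi,\cdot,\cdot)+i\nabla\xi\big)=\theta+\operatorname{div}\eta+Q(\eta).\tag{1}$$
Here $Q$ is a universal smooth function of $(\rho A,\rho^2\nabla A,\rho^{-1}\eta,\nabla\eta)$ that vanishes to second order in the last two variables. If $[A]_2\lesssim\rho^{-1}$ and $\rho^{-1}[\eta]_1$, $\rho^{-1}[\eta']_1$ are small, it follows that
$$[Q(\eta)-Q(\eta')]_0\lesssim\rho^{-2}\big([\eta]_1+[\eta']_1\big)[\eta-\eta']_1.\tag{2}$$

Over an SL plane, the graph $x+J\nabla h(x)$ has metric $I+(D^2h)^2$ and angle $F(D^2h)$, where $F(B)=\operatorname{tr}\arctan B$. If the graph is SL, the coordinates $x$ are harmonic on it, so
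$$DF(D^2h)[D^2V]=\operatorname{tr}\big((I+(D^2h)^2)^{-1}D^2V\big)=\Delta_{\rm graph}V.\tag{3}$$

### 2.4 Lawlor necks

An ordered transverse pair $(\Pi^+,\Pi^-)$ of linear SL planes is $SU(m)$-equivalent to $(\mathbb R^m,\Pi_\phi)$, where
$$\Pi_\phi=\operatorname{diag}(e^{i\phi_j})\mathbb R^m,\qquad \phi_j\in(0,\pi),\qquad \textstyle\sum\phi_j=n\pi,\qquad 1\le n\le m-1.$$
The integer $n$ is locally constant, and reversing the order replaces it by $m-n$. Call the pair a *Lawlor pair* if $n=1$. Call a transverse double point a *Lawlor point* if its tangent planes form a Lawlor pair in some order. **For $m=3$, every transverse double point is a Lawlor point.**

Put $\Gamma(x)=|x|^{2-m}/(2-m)$ and $\kappa=\operatorname{vol}(S^{m-1})$. For each Lawlor pair and each $s>0$ there is a properly embedded SL $N\cong\mathbb R\times S^{m-1}$, with $0\notin N$, whose ends are graphs over $\Pi^\pm$ with potentials
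$$g^\pm=\pm s\Gamma+O_*(|x|^{-m}).\tag{4}$$

Indeed, Lawlor's neck ([La], [Hv, Theorem 7.78]) is $\{(z_j(y)e_j)_j:y\in\mathbb R,\ e\in S^{m-1}\}$, where
$$z_j=e^{i\vartheta_j(y)}\sqrt{\mu_j^{-1}+y^2},\qquad \vartheta_j(y)=\int_{-\infty}^y\frac{\mu_j\,du}{(1+\mu_ju^2)\sqrt{P(u)}},\qquad P(u)=\frac{\prod_j(1+\mu_ju^2)-1}{u^2}.$$
The $\mu_j>0$ can be chosen so that $\vartheta_j(+\infty)=\phi_j$. Both $\vartheta_j$ at $-\infty$ and $\phi_j-\vartheta_j$ at $+\infty$ equal $s|y|^{-m}(1+O_*(y^{-2}))$, with $s=m^{-1}(\prod\mu_j)^{-1/2}$. This gives (4). Dilation by $\lambda$ multiplies $s$ by $\lambda^m$.

## 3. Gluing with the singularities held fixed

Let $q_a$ be the Lawlor points of a conifold $X$. Label their preimages $x_a^\pm$ so that the tangent planes $(\Pi_a^+,\Pi_a^-)$ form a Lawlor pair. Define $\ell_a\in\mathcal O(X)^*$ by
$$\ell_a(\psi)=\psi(x_a^+)-\psi(x_a^-).$$
Call $X$ *balanced* if every element of $\mathcal O(X)^*$ is a nonnegative combination of the $\ell_a$.

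**Theorem 3.1.** *Let $X$ be balanced. Let $K\subset M$ be a closed set containing no $x_a^\pm$, with $\iota(K)$ bounded, and let $\varepsilon>0$ and $k\in\mathbb N$. Form $M'$ by deleting sufficiently small discs about the $x_a^\pm$ and joining the two boundary spheres by a cylinder for each $a$. Then there is a conifold $X'=(M',\iota')$ without Lawlor points, with the same vertices and the same cones $C_p$ and $C_\infty$, such that:*

**(a)** *$\|\iota'-\iota\|_{K,k}<\varepsilon$.*

**(b)** *$\iota'(M'\setminus K)$ lies within distance $\varepsilon$ of $\iota(M\setminus K)$.*

**(c)** *For each path in $M$ with endpoints in $K$, there is a path in $M'$ with the same endpoints whose image lies within $\varepsilon$ of the image of the first.*

**(d)** *$X'$ belongs to a family of conifolds $(M',\iota'_\gamma)$ without Lawlor points, indexed by $\gamma=(\gamma_p)\in G^S$ near the identity, with singular cones $\gamma_p(p+C_p)$ and the same $C_\infty$. The map $(\gamma,y)\mapsto\iota'_\gamma(y)$ is $C^1$, and uniformly in $\gamma$,*
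$$|\iota'_\gamma-\gamma_p(p+r\sigma)|\lesssim r^{\nu_p-1}\ \text{ on }E_p,\qquad|\partial_\gamma\iota'_\gamma|\lesssim r^{-3/2}\ \text{ on }E_\infty.$$
*As $\gamma\to1$, $\iota'_\gamma\to\iota'$ uniformly and the double points approach those of $\iota'$. Moreover $\|\iota'_\gamma-\iota'\|_{K,k}\to0$, provided $\gamma_p=1$ for all $p\in\overline{\iota(K)}$.*

*Proof.* Write $-\sum\ell_a$ as a nonnegative combination of the $\ell_a$. This gives $s_a>0$ with
$$\textstyle\sum_a s_a\ell_a=0.\tag{5}$$
Let $N_a$ be the neck for $(\Pi_a^+,\Pi_a^-)$ with parameter $s_a$. After multiplying all $s_a$ by a small constant, the ends of $N_a$ are graphs over $|x|>1/2$.

**Step 1: the approximate solution.** Near $x_a^\pm$, write $\iota=q_a+x+J\nabla h(x)$ on the disc $\{|x|<4r_0\}\subset\Pi_a^\pm$, with $h=O_*(|x|^3)$. We omit the indices $a,\pm$ when working on one disc.

Fix $r_0\ll\varepsilon$ such that the closed discs are disjoint and miss $K$. We may assume $\rho=w=1$ on them. Let $M^\circ$ be the complement of the discs. Below, $t>0$ is small, and implicit constants may depend on $r_0$ but not on $t$.

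Let $\chi$ be a smooth cutoff with $\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[3,\infty)$. On each annulus $t<|x|<4r_0$ set
$$\chi_1=\chi(|x|/t),\qquad \chi_2=1-\chi(|x|/r_0),\qquad g_t(x)=t^2g(x/t),\qquad H=\chi_1h+\chi_2g_t .$$
The graphs $q_a+x+J\nabla H$ join $\iota|_{M^\circ}$ smoothly to the compact cores of the necks $q_a+tN_a$. This defines a Lagrangian immersion $\iota_t$ of $M'$. Its angle $\theta_t$ equals $F(D^2H)$ on the annuli and zero elsewhere.

Let $\tau$ equal $t$ on the cores, $|x|$ on the annuli, and $4r_0$ on $M^\circ$. Extend $\rho$ and $w$ by $1$ over the necks. We use the radius function $\rho_t=\tau\rho$; at this scale $\iota_t$ has bounded geometry of all orders, uniformly in $t$. Define
$$U=w\,(t/\tau)^m,\qquad W=U\big((t/\tau)^{1/2}+\tau^{1/2}\big).$$
These weights satisfy
$$U\lesssim1,\qquad t^{1/4}U\lesssim W,\qquad U^2\lesssim W,\qquad \tau^{1/2}U\lesssim t^{1/2}.\tag{6}$$
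Let $\mathcal E$ be the Banach space of closed $1$-forms on $M'$ with norm $\sup[\eta]_1/(\rho_tU)$. Let $\mathcal F$ be the Banach space of functions with norm $\sup[f]_0/W$.

On an annulus, let $\Delta_0,\Delta_M,\Delta_N,\Delta_t$ be the Laplacians of the graphs with potentials $0,h,g_t,H$. In all scale-invariant norms, $D^2g_t$ and $D^2(H-h)$ are $O(U)$, while $D^2h$ and $D^2(H-g_t)$ are $O(\tau)$. Also $U\approx1$ where $\chi_1\ne1$, and $\tau\approx1$ where $\chi_2\ne1$. Consequently, for any function $V$,
$$[(\Delta_t-\Delta_M)V]_0+[(\Delta_N-\Delta_0)V]_0+[\Delta_t(\chi_1V)-\Delta_MV]_0\lesssim U\cdot\tau^{-2}[V]_2,\tag{7}$$
$$[(\Delta_t-\Delta_N)V]_0+[(\Delta_M-\Delta_0)V]_0+[\Delta_t(\chi_2V)-\Delta_NV]_0\lesssim \tau\cdot\tau^{-2}[V]_2.\tag{8}$$

**Step 2: two model problems.** In both, the solution can be chosen to depend linearly and boundedly on the data.

*Outer problem.* On $M\setminus\{x_a^\pm\}$, take $\tau=|x|$ on the punctured discs. Suppose $[f]_0\lesssim w\tau^{1/2-m}$, and suppose the numbers $b_a^\pm$ satisfy
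$$\int_Mf\psi+\kappa\sum_a\big(b_a^+\psi(x_a^+)+b_a^-\psi(x_a^-)\big)=0\quad\text{for all }\psi\in\mathcal O(X).\tag{9}$$
Then $\Delta u=f$ has a solution with $[u]_2\lesssim\rho^2w$ on $M^\circ$ and, on the discs,
$$u=b_a^\pm\Gamma+v^M,\qquad [v^M]_2\lesssim|x|^{5/2-m}.$$

To see this, treat the punctures as ends with weight $5/2-m\in(2-m,0)$. Harmonic functions that are $O(|x|^{-1/2})$ extend smoothly across the punctures. So the obstructions in the Fredholm theorem are exactly the elements of $\mathcal O(X)$. On a punctured disc, $\Delta_M(\chi_2\Gamma)=O_*(|x|^{2-m})$, and Green's formula gives $\int\psi\,\Delta_M(\chi_2\Gamma)=-\kappa\psi(x_a^\pm)$. Thus (9) says that $f-\sum b_a^\pm\Delta_M(\chi_2\Gamma)$ lies in the image of $\Delta$.

*Inner problem.* On $N=N_a$, suppose $[f]_0\lesssim|x|^{-m-1/2}$ (with $|x|$ read as $1$ on the core) and $\kappa(b^++b^-)=\int_Nf$. Then $\Delta u=f$ has a solution whose form on each end is
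$$u=b^\pm\Gamma+\text{const}+v^N,\qquad[v^N]_2\lesssim|x|^{3/2-m}.$$

To see this, let $\chi^\pm$ be cutoffs to the two ends, and use the weight $3/2-m$. The obstructions are the harmonic functions $\psi=O(|x|^{1/2})$. The metric is Euclidean up to $O_*(|x|^{-2m})$, so these have the standard expansions $\psi=c^\pm+e^\pm\Gamma+O_*(|x|^{3/2-m})$. Green's formula gives
$$e^++e^-=0,\qquad\int|d\psi|^2=\kappa e^+(c^+-c^-),\qquad\int\psi\,\Delta\chi^+=-\kappa e^+.$$
Hence the functional $\psi\mapsto\int\psi\Delta\chi^+$ has exactly the constants as its kernel.

The function $f'=f-\sum b^\pm\Delta(\chi^\pm\Gamma)$ has integral zero. So, for a suitable constant $c'$, the function $f'-c'\Delta\chi^+$ annihilates every $\psi$ and lies in the image of $\Delta$. This proves the claim.

**Step 3: $\operatorname{div}:\mathcal E\to\mathcal F$ has a right inverse $\mathcal R$ bounded independently of $t$.** Let $\|f\|_{\mathcal F}\le1$. Put $f_M=\chi(\tau/\sqrt t)f$ and write $f-f_M=\sum f_a$, with $f_a$ supported in the $a$-th neck. By the definition of $W$, $t^{-m}f_M$ is a bounded datum for the outer problem. Likewise $f_a$, regarded as a function on $N_a$, is a bounded datum for the inner problem. Set
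$$b_a^+=\kappa^{-1}\int_{N_a}f_a+e_a,\qquad b_a^-=-e_a .$$
Since the $\ell_a$ span $\mathcal O(X)^*$, we can choose the $e_a$ linearly and boundedly in $f$ so that (9) holds for $t^{-m}f_M$. Let $u$ and $u_a$ solve the outer and inner problems with these same numbers $b_a^\pm$.

On each annulus put
$$V_0=t^mb\,\Gamma,\qquad V_M=t^mv^M,\qquad V_N=t^2v^N(x/t).$$
Then $\Delta_0V_0=0$, $\Delta_M(V_0+V_M)=f_M$ and $\Delta_N(V_0+V_N)=f_a$. Moreover,
$$\tau^{-2}[V_0]_2\lesssim U,\qquad\tau^{-2}[V_M]_2\lesssim U\tau^{1/2},\qquad\tau^{-2}[V_N]_2\lesssim U(t/\tau)^{1/2}.$$

Define $\mathcal Pf$ to be $t^mdu$ on $M^\circ$, $t^2du_a$ on the cores, and $d(V_0+\chi_1V_M+\chi_2V_N)$ on the annuli. These pieces fit together to give a closed form with $\|\mathcal Pf\|_{\mathcal E}\lesssim1$. The error $\operatorname{div}\mathcal Pf-f$ vanishes off the annuli. On them it equals
$$(\Delta_t-\Delta_M-\Delta_N+\Delta_0)V_0+\big(\Delta_t(\chi_1V_M)-\Delta_MV_M\big)+\big(\Delta_t(\chi_2V_N)-\Delta_NV_N\big).$$
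Both (7) and (8) apply to the first term. The three terms are therefore bounded in $[\cdot]_0$ by multiples of
$$U\min(U,\tau),\qquad U^2\tau^{1/2},\qquad U\tau(t/\tau)^{1/2}.$$
Each is $\lesssim t^{1/2}U\lesssim t^{1/4}W$. Thus $\|\operatorname{div}\mathcal P-I\|\lesssim t^{1/4}$, and we take $\mathcal R=\mathcal P(\operatorname{div}\mathcal P)^{-1}$.

**Step 4: the leading correction.** By (5), the outer problem with $f=0$ and $b_a^\pm=\pm s_a$ has a solution $u_0$. Define $V_0$ and $V_M$ from $u_0$ as above, so that $\Delta_M(V_0+V_M)=0$. Let $\eta_0$ be the closed form equal to $t^mdu_0$ on $M^\circ$, to $d((1-\chi_2)V_0+\chi_1V_M)$ on the annuli, and to zero on the cores. We claim that
$$[\eta_0]_1\lesssim\rho_tU\tau^{1/2},\qquad\|\theta_t+\operatorname{div}\eta_0\|_{\mathcal F}\lesssim t^{1/4}.\tag{10}$$
The first bound is immediate. The function in the second bound vanishes off the annuli. By (6), it suffices to show that it is $O(t^{1/2}U)$ in $[\cdot]_0$ on them.

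Suppose first that $\tau\ge\sqrt t$, so $\chi_1=1$. By (3) and (7),
$$\theta_t=\Delta_M(\chi_2g_t)+O(U^2),\qquad\operatorname{div}\eta_0=-\Delta_M(\chi_2V_0)+O(U^2).$$
By (4), $\tau^{-2}[g_t-V_0]_2\lesssim U(t/\tau)^2$. So the sum is $O(tU)$.

Suppose next that $\tau\le2\sqrt t$, so $\chi_2=1$. Put $B_1=D^2(\chi_1h)$ and $B_2=D^2g_t$. Since $F(B_2)=F(0)=0$,
$$\theta_t=\big(F(B_1+B_2)-F(B_1)-F(B_2)+F(0)\big)+F(B_1).$$
The bracket is $O([B_1]_0[B_2]_0)=O(\tau U)$. The last term is $O(\tau)$ and vanishes for $\tau\ge3t$, so it is also $O(\tau U)$. By (7) and (8),
$$\operatorname{div}\eta_0=\Delta_t(\chi_1V_M)=-(\Delta_M-\Delta_0)V_0+O(U^2\tau^{1/2})=O(\tau U+t^{1/2}U).$$
This proves (10).

**Step 5: the nonlinear equation.** By (1), $\iota_t^{\eta_0+\mathcal Rf}$ is SL if
$$f=\mathcal T(f):=-(\theta_t+\operatorname{div}\eta_0)-Q(\eta_0+\mathcal Rf).$$
For small $f,f'\in\mathcal F$, the estimates (2), (6) and (10) give
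$$\|\mathcal T(0)\|\lesssim t^{1/4},\qquad\|\mathcal T(f)-\mathcal T(f')\|\lesssim\big(t^{1/4}+\|f\|+\|f'\|\big)\|f-f'\|.$$
So $\mathcal T$ is a contraction of a ball of radius $O(t^{1/4})$. At its fixed point $f$, the operator $I-D\mathcal T(f)$ is invertible.

Put $\eta=\eta_0+\mathcal Rf$ and $\iota'=\iota_t^\eta$. Then
$$\rho_t^{-1}[\eta]_1\lesssim t^{1/4}\ \text{ on }M',\qquad[\eta]_1\lesssim t^m\rho w\ \text{ on }M^\circ.\tag{11}$$
Local primitives of $\eta$ are $C^{2,\alpha}$ solutions of a smooth, uniformly elliptic equation, so they are smooth. On $M^\circ$ this equation does not depend on $t$ and is solved by zero. Rescaled Schauder estimates therefore give $|\nabla^j(\iota'-\iota)|\lesssim t^m\rho^{1-j}w$ for every $j$, on $K$ and on the ends.

This proves (C1) and (a). The $a$-th neck lies within $O(r_0)$ of $q_a$, which together with (11) gives (b). For (c), reroute the path around the discs along their boundary spheres.

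**Step 6: self-intersections.** Since $0\notin N_a$, (11) gives $|\iota'-q_a|\approx\tau$ on the $a$-th neck. Repeat the proof of Lemma 2.1 as $t\to0$. The only new case is that of distinct points $x_t,y_t$ whose common image tends to some $q_a$.

Such points lie in the $a$-th neck, with $\tau(x_t)\approx\tau(y_t)\to0$. Dilate by $1/\tau(x_t)$ about $q_a$. By (11), a subsequence of the maps converges locally in $C^1$ to the inclusion of either a dilate of $N_a$ or $(\Pi_a^+\cup\Pi_a^-)\setminus\{0\}$. Both are embedded, which is a contradiction.

So (C2) holds for small $t$. Every remaining double point is close to a non-Lawlor double point of $X$, and hence is not a Lawlor point.

**Step 7: moving the cones.** Now fix $t$. Write $\gamma_p=\exp Z_p$. The vector field $Z_p$ has a Hamiltonian depending linearly on $Z_p$. Cut these Hamiltonians off in disjoint balls about the vertices, and let $\Phi_\gamma$ be the time-one flow of their sum. For $\gamma$ near $1$, $\Phi_\gamma$ equals $\gamma_p$ on a fixed neighbourhood of $p$ and is the identity outside a fixed compact set.

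The metric, cubic form and angle of the Lagrangian immersion $\Phi_\gamma\circ\iota_t$ depend smoothly on $\gamma$. Outside a compact subset of $M'$ they do not depend on $\gamma$. Hence the map sending $(\gamma,f)$ to the angle of $(\Phi_\gamma\circ\iota_t)^{\eta_0+\mathcal Rf}$ is $C^1$ with values in $\mathcal F$. Its $f$-derivative at our solution is $I-D\mathcal T(f)$.

The implicit function theorem gives a $C^1$ family of solutions $f_\gamma\in\mathcal F$, and thus SL immersions $\iota'_\gamma$. The end estimates and the uniform convergence in (d) follow from the definition of $\mathcal E$. The Schauder estimates of Step 5 hold uniformly in $\gamma$. They give (C1) and, by interpolation, convergence in $\|\cdot\|_{K,k}$. Finally, Lemma 2.1 applied to $\Phi_\gamma^{-1}\circ\iota'_\gamma$ gives (C2) and the statements about double points. ∎

## 4. Adding planes and cones

All planes in this section are SL. We write $B_R$ for the closed ball of radius $R$ about $0$.

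We will use the following general position fact. If $X$ is a conifold and $P$ is an affine plane, then for almost every $\gamma\in G$ the union $X\sqcup\gamma P$ is a conifold and $\gamma P$ misses a given finite set. This follows from Sard's theorem. A generic rotation separates the links at infinity, since $2(m-1)<2m-1$. A generic translation then gives transversality and avoids finitely many points, including the vertices and double points of $X$.

**Lemma 4.1.** *There is $c=c(m)\in(0,1)$ with the following property. For every linear plane $\Pi$ and every $z\in\mathbb C^m$, there are Lawlor pairs $(\Pi,\Pi')$ and $(\Pi'',\Pi)$ such that both $\Pi'$ and $\Pi''$ have distance at least $c|z|$ from $z$.*

*Proof.* We may take $\Pi=\mathbb R^m$. Fix $\phi,\phi'\in(0,\pi)^m$, each with sum $\pi$, such that $\phi_j\ne\phi_j'$ for all $j$. Then $\Pi_\phi\cap\Pi_{\phi'}=0$. By compactness of the unit sphere, one of these two planes has distance at least $c|z|$ from $z$. For $\Pi''$, use $\Pi_{-\phi}$ and $\Pi_{-\phi'}$. ∎

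Call an open set $\mathcal A$ of affine planes *sufficient* for $X$ if each component of $M$ contains a point $y$ with the following property: there are $P',P''\in\mathcal A$ through $\iota(y)$ whose directions make $(T_y,P')$ and $(P'',T_y)$ Lawlor pairs. Here $T_y$ is the tangent plane at $y$.

Every component of a conifold is unbounded. So Lemma 4.1 shows that the planes missing a given ball $B_R$ are always sufficient.

**Lemma 4.2.** *If $\mathcal A$ is sufficient for $X$, one can add finitely many planes of $\mathcal A$ to $X$ to obtain a balanced conifold. Each added plane meets $X$ in a Lawlor point, and the planes can be chosen to miss a given finite set.*

*Proof.* The points $y$ with the above property form an open set that meets every component. By unique continuation, no nonzero $\psi\in\mathcal O(X)$ vanishes on this set. So it contains points $y_1,\dots,y_d$ whose evaluation functionals $\mathrm{ev}_{y_j}$ form a basis of $\mathcal O(X)^*$.

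Add both planes $P',P''$ at each $y_j$. The obstruction space does not change, because its elements vanish on planes. The new Lawlor points contribute the functionals $\pm\mathrm{ev}_{y_j}$, whose convex hull contains $0$ in its interior.

Now move the planes slightly into general position, one at a time. These Lawlor points persist, and the convex hull of their functionals still contains $0$ in its interior. Any further Lawlor points only enlarge the convex hull. ∎

The *Lawlor graph* of a conifold has one node for each component of $M$ and one edge for each Lawlor point. If it is connected, so is the manifold $M'$ of Theorem 3.1.

**Lemma 4.3.** *One can add finitely many planes missing $B_R$ to any conifold to obtain a conifold with connected Lawlor graph.*

*Proof.* Call two linear planes adjacent if they form a Lawlor pair in some order. Adjacency is an open symmetric relation, and every plane has a neighbour. The classes of the equivalence relation it generates are therefore open. The SL Grassmannian is connected, so any two planes are joined by a chain of adjacent planes.

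For each component, choose an affine plane that misses $B_R$ and meets that component in a Lawlor point. Join the directions of these planes by chains, and translate the intermediate planes off $B_R$. Consecutive planes still meet, since they are transverse. Finally, perturb the planes into general position. ∎

A prescribed cone $p+C$ cannot be moved into general position. We replace it by a conifold that has the same singularity and can be moved.

**Lemma 4.4.** *Let $X$ be a conifold, $Z$ a finite set, $p\notin\iota(M)\cup S\cup Z$, and $C$ a cone. There is a conifold $Y$ missing $Z$, with single vertex $p$ and cone $C$, such that $X\sqcup Y$ is a conifold. If $p+\overline C$ misses $B_R$ and $c|p|>R$, then $Y$ can be chosen to miss $B_R$.*

*Proof.* Regard $C$ as a conifold with vertex $0$. Let $\mathcal A$ consist of the affine planes whose direction $\Pi$ satisfies $(p+\Pi)\cap B_R=\emptyset$. If no ball is given, let $\mathcal A$ consist of all planes. By Lemma 4.1 with $z=p$, the set $\mathcal A$ is sufficient for $C$.

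Lemma 4.2 and Theorem 3.1(d) give a family $\iota'_\gamma$, with $\gamma\in G$ near $1$. Its cone at infinity $D$ is the union of $C$ and the directions of the added planes. In particular, $p+\overline D$ misses $B_R$.

Write $\gamma z=Tz+v$ and put $j_\gamma=\gamma^{-1}\circ\iota'_\gamma$. Each $j_\gamma$ has vertex $0$ and cone exactly $C$. Its image lies within a uniformly bounded distance of its cone at infinity $T^{-1}D$. On $E_\infty$,
$$\partial_vj_\gamma=-T^{-1}+O(r^{-3/2}).$$
So there is $R_1$ such that, for all $\gamma$ near $1$, the derivative $\partial_vj_\gamma$ is invertible wherever $|j_\gamma|\ge R_1$. We may also assume that all double points of $j_\gamma$ lie in $B_{R_1}$.

Let $Y_\gamma=p+\lambda j_\gamma$. Choose $\lambda>0$ so small that $p+B_{\lambda R_1}$ misses the closed set $\iota(M)\cup S\cup Z$, and that $Y_\gamma$ misses $B_R$ for $\gamma$ near $1$. Then $X$ misses the vertex and the double points of $Y_\gamma$.

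The $C^1$ map $(\gamma,y,x)\mapsto Y_\gamma(y)-\iota(x)$ is a submersion at each of its zeros. Its zero set has dimension $\dim G$, so Sard's theorem for $C^1$ maps applies to the projection of this set to $G$. Hence $Y_\gamma$ is transverse to $X$ for almost every $\gamma$ near $1$.

In the same way, almost every $Y_\gamma$ misses $S$, $Z$ and the double points of $X$. For almost every $T$, the link of $T^{-1}D$ misses the link at infinity of $X$. Any $\gamma$ with all these properties gives the required $Y$. ∎

## 5. Proofs of the main results

**Proposition 5.1.** *Let $X$ be a conifold without Lawlor points, and let $K=\iota^{-1}(B_R)$. Let $(p_i,C_i)$ be finitely many points and cones, with the $p_i$ distinct and not in $S$, such that $p_i+\overline{C_i}$ misses $B_R$ and $c|p_i|>R$. Let $\varepsilon>0$ and $k\in\mathbb N$.*

*Then there is a connected conifold $X'$ without Lawlor points whose vertices and singular cones are those of $X$ together with the $(p_i,C_i)$. A neighbourhood of $K$ is identified with an open subset of $M'$, and:*

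1. *$\|\iota'-\iota\|_{K,k}<\varepsilon$.*
2. *$|\iota'|>R-\varepsilon$ on $M'\setminus K$.*
3. *If two points of $K$ are joined in $M$ by a path on which $|\iota|<L$, then they are joined in $M'$ by a path on which $|\iota'|<L+\varepsilon$.*

*If $X$ is empty, a connected conifold without Lawlor points and with singular data $(p_i,C_i)$ exists without any hypothesis involving $R$.*

*Proof.* Choose $R'>R$ such that the hypotheses on the $(p_i,C_i)$ still hold for $R'$. All planes and conifolds added below are chosen to miss $B_{R'}$.

**Step 1: move $X$ off the new vertices.** Suppose that $\iota(M)$ contains some of the $p_i$, and call those points *marked*. Delete their preimages. Regard each marked point $p$ as a vertex whose cone $D_p$ consists of the one or two tangent planes there. The result is a conifold, since $\nu(D_p)<3$.

Balance it by Lemma 4.2, using planes that miss all the $p_i$, and apply Theorem 3.1. This is allowed because all Lawlor points lie on the new planes, hence outside $B_{R'}$. If the tolerance is small, the glued conifold stays a positive distance from the unmarked $p_i$.

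Now use Theorem 3.1(d). Take $\gamma_p=1$ at the original vertices. At a marked point $p$, take $\gamma_p$ to be translation by $\delta v_p$, where $v_p\notin\overline{D_p}$ and $\delta>0$ is small. Since $\overline{D_p}$ is a union of linear planes, $|\delta v_p+r\sigma|\gtrsim r$. So on $E_p$,
$$|\iota'_\gamma-p|\ge|\delta v_p+r\sigma|-O(r^{\nu_p-1})>0$$
for $r$ below a bound independent of $\delta$. On the rest of the manifold, $\iota'_\gamma$ misses $p$ for small $\delta$ by uniform convergence. It misses the unmarked $p_i$ for the same reason.

Each sheet at $p+\delta v_p$ extends across the puncture as the gradient graph of a $C^{2,\nu_p-2}$ solution of $F(D^2u)=0$. Such a solution is smooth, so we may fill in the punctures. Their tangent planes have not changed, so no Lawlor point appears.

We obtain a conifold without Lawlor points that has the original singular data and misses all the $p_i$. It satisfies 1–3 with a tolerance as small as we like. In particular we may assume that it maps $K$ into $B_{R'}$.

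**Step 2: insert, connect and glue.** Add the new singularities one at a time by Lemma 4.4, taking $Z$ to be the set of points not yet added. Make the Lawlor graph connected by Lemma 4.3. Then balance by Lemma 4.2, which keeps the graph connected.

Every Lawlor point lies on an added piece, so none has a preimage in $K$. Theorem 3.1 now gives $X'$, and its conclusions (a)–(c) give 1–3.

If $X$ is empty, perform only Step 2, with no ball to avoid. ∎

### Proof of Theorem A

If $I$ is empty, take a plane. If $I$ is finite and nonempty, use the last assertion of Proposition 5.1. When $m=3$, a conifold without Lawlor points is embedded.

Now let $I$ be infinite. Put $R_n=R_0+2n$, with $R_0$ large and chosen so that no $|p_i|$ equals any $R_n$. Let $I_n$ be the set of $i$ for which $p_i+\overline{C_i}$ meets $B_{R_n}$ or $c|p_i|\le R_n$. These sets are finite and increase to $I$.

We construct connected conifolds $X_n=(M_n,\iota_n)$ without Lawlor points and with singular data $(p_i,C_i)_{i\in I_n}$. The finite case gives $X_1$. Given $X_n$, put
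$$K_n=\iota_n^{-1}(B_{R_n}),\qquad K_n'=\iota_n^{-1}(B_{R_n-1}).$$
By Lemma 2.1 there is $\varepsilon_n>0$ with the following property. Any map within $\varepsilon_n$ of $\iota_n$ in $\|\cdot\|_{K_n,1}$ restricts on $K_n'$ to an immersion satisfying (C2), with finitely many double points, and with none if $m=3$.

Obtain $X_{n+1}$ from Proposition 5.1, with $R=R_n$, the data indexed by $I_{n+1}\setminus I_n$, and $k=n$. Choose $\varepsilon\le2^{-n-1}$ so small that
$$\sup_{K_n}|\iota_{n+1}-\iota_n|\le2^{-n-1},\qquad\|\iota_{n+1}-\iota_n\|_{K_l,n}\le2^{-n}\varepsilon_l\quad\text{for all }l\le n.$$
Here the norm on $K_l$ is the one defined by $X_l$. On $K_l$ it is equivalent to the norm defined by $X_n$, because the coordinates and rates on the ends at old vertices never change.

Each $K_n$ lies in the interior of $K'_{n+1}$. So $M=\bigcup K_n$ is a manifold without boundary. The maps $\iota_n$ converge in every norm $\|\cdot\|_{K_l,k}$ to a map $\iota$ with $\|\iota-\iota_l\|_{K_l,1}\le\varepsilon_l$. The limit is therefore an SL immersion with the required expansion on the end at each $p_i$. It misses all the $p_i$ and has only transverse double points, with none if $m=3$.

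By conclusion 2 of Proposition 5.1 and the bounds above, $|\iota|\ge R_n-3/2$ on $M\setminus K_n'$. Each $K_n'$ lies in the union of a compact set and finitely many ends at vertices. Hence $\iota$ is proper as a map into the complement of the vertices, and assertions 1 and 2 of the theorem hold.

It remains to show that $M$ is connected. Any two points of $M$ lie in some $K_n$. They are joined in $M_n$ by a path on which $|\iota_n|<L$, for some $L$. By conclusion 3 of Proposition 5.1, for every $l\ge n$ they are joined in $M_l$ by a path on which $|\iota_l|<L+1$. Once $R_l>L+1$, this path lies in $K_l\subset M$. ∎

### Proof of Corollary B

Take the connected conifold constructed for the finite family. Delete the part $\{r>r_3\}$ of $E_\infty$ for a large $r_3$. Also delete a small open disc about one preimage of each double point. What remains is connected, and $\iota$ is injective on it. Its image, together with the vertices, is compact. ∎

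### Proof of Corollary C

Fix a non-planar cone $C\subset\mathbb C^3$, for example the Harvey–Lawson cone [HL], and a unit vector $e\notin C$. For each point $p_i$ of the given set, choose $T_i\in SU(3)$ with $|p_i|\,T_ie=-p_i$. Then
$$\operatorname{dist}(0,\,p_i+T_i\overline C)=|p_i|\operatorname{dist}(e,\overline C),$$
so the family $p_i+T_i\overline C$ is locally finite. Apply Theorem A.

The image, oriented by $\operatorname{Re}\Omega$, has locally finite volume. It has no boundary at $p_i$, since its cross-sections there have area $O(r^2)$. It is therefore a calibrated locally integral current without boundary. It is smooth away from the $p_i$, and it has the non-planar tangent cone $T_iC$ at $p_i$. ∎
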